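# The moduli space $\overline M_{0,7}$ in arbitrary characteristic: explicit pseudo-automorphisms and effective divisors

Claude

*Autonomous unpublished manuscript*

## Abstract

We prove that, in every characteristic and for every $n\ge7$, the space $\overline M_{0,n}$ has a non-polyhedral effective cone and is not a Mori dream space. This was known over $\mathbb C$, and in positive characteristic for $n\ge10$. The proof uses an explicit involution of $\overline M_{0,7}$, read off from the kernel of a matrix of differences attached to the Fano plane, in the spirit of the determinantal solution of the dSKP recurrence. The icosahedron gives a second involution. In characteristic other than $2,3$, we show that these two involutions and $S_7$ generate all pseudo-automorphisms of $\overline M_{0,7}$. We also determine its effective cone modulo the components of the anticanonical divisor: it is spanned by two orbits of prime divisors.

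## 1 Introduction

Hu and Keel [HK00] asked whether the moduli space $\overline M_{0,n}$ of stable rational curves is a *Mori dream space*, that is, whether its Cox ring is finitely generated. This holds for $n\le6$ [Cas09]. For $n=6$, the effective cone is spanned by the boundary and the Keel–Vermeire divisors [Ver02, HT02].

In characteristic zero, the answer was shown to be negative for $n\ge134$ [CT15], $n\ge13$ [GK16], $n\ge10$ [HKL18] and $n\ge8$ [Mul25]. Recently Braun [Bra26] settled $n=7$ over $\mathbb C$, by producing infinitely many rigid extremal divisors. Finite lists of such divisors had been found in [CT13, Opi16, DGJ17, DSJ22]. In positive characteristic, the best result we know is that of Castravet, Laface, Tevelev and Ugaglia [CLTU23], for $n\ge10$. The cases $n=7,8,9$ do not follow formally from the complex ones, since the effective cone depends on the characteristic [DSJ22].

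Our starting point is the solution of the dSKP recurrence by Affolter, de Tilière and Melotti [AdTM22]. They place the initial data in a matrix whose entries are *differences* of the data, and they recover the solution from a *kernel vector* of a transposed matrix [AdTM22, Proposition 3.2, Theorem 5.3]. We apply this idea to the Fano plane and to the icosahedron. In each case, the kernel turns seven points of $\mathbb P^1$ into seven new points. The resulting maps $\Phi$ and $\Psi$ are *pseudo-automorphisms* of $X=\overline M_{0,7}$, meaning birational self-maps that are isomorphisms in codimension one. The first map gives the following.

**Theorem 1.1.** *Over an algebraically closed field of any characteristic, the orbit of a boundary divisor $\delta_{123}$ under the group generated by $S_7$ and $\Phi$ spans infinitely many extremal rays of $\overline{\mathrm{Eff}}(X)$. For every $n\ge7$, the cone $\overline{\mathrm{Eff}}(\overline M_{0,n})$ is not polyhedral, and $\overline M_{0,n}$ is not a Mori dream space.*

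Over $\mathbb C$, the second assertion is due to Braun and Mullane. Our proof is independent of theirs.

**Example 1.2.** Let $S_7(x)$ be the dSKP polynomial expressing that the pairs $\{x_1,x_3\}$, $\{x_2,x_6\}$, $\{x_4,x_5\}$ are in involution. Its zero set is a Keel–Vermeire divisor. For $y=\Phi(x)$, the brackets $\langle y_1y_2\rangle$, $\langle y_2y_4\rangle$, $\langle y_1y_4\rangle$ are, up to sign,
$$(x_4-x_5)S_7(x),\qquad (x_1-x_3)S_7(x),\qquad (x_2-x_6)S_7(x).$$
Thus $\Phi$ exchanges this divisor with the boundary divisor $\delta_{124}$.

We then describe the structure behind these rays. The class $-3K_X$ is the sum of the $21$ boundary divisors $D_{ij}$ along which two points collide. Let $N$ be the quotient of $\mathrm{Pic}(X)\otimes\mathbb R$ by their span. Over $\mathbb C$, it is the space of divisor classes of the model of Moon [Moo14] that contracts them. It carries a quadratic form $q$ of signature $(1,20)$, see Section 2.2.

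Consider the pencil of binary cubics spanned by $\{x_1,x_2,x_3\}$ and $\{x_4,x_5,x_6\}$. Let $H$ be the divisor along which the member through $x_7$ has its two other roots equal. Let $\Gamma$ be the group generated by $S_7$, $\Phi$ and $\Psi$, and let $\mathcal R$ be the union of the $\Gamma$-orbits of $\delta_{123}$ and $H$.

**Theorem 1.3.** *Suppose that the characteristic is not $2$ or $3$. A prime divisor $P$ satisfies $q(P)<0$ if and only if $P\in\mathcal R$. The closure of the image of $\mathrm{Eff}(X)$ in $N$ is the closed convex cone spanned by $\mathcal R$.*

Dually, this determines the whole $K_X$-trivial face of the cone of nef curves of $X$. It does not list all extremal rays of the $42$-dimensional cone $\overline{\mathrm{Eff}}(X)$, since a divisor may be extremal there without being extremal in $N$.

The automorphism group of $X$ is $S_7$ [BM13]. Our last result is the analogue in codimension one.

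**Theorem 1.4.** *Suppose that the characteristic is not $2$ or $3$. The group of pseudo-automorphisms of $X$ is generated by $S_7$ and the two involutions $\Phi$ and $\Psi$.*

Several ingredients come from earlier work. Matrices of three-term relations give the equations of hypertree divisors in [CT13]. The rescaling that defines $\Psi$ is a non-orientable version of the Coulomb gauges of [KLRR22]. Covering curves are used as in [HT02]. The use of the Leech lattice is Borcherds' method [Bor87], first applied to K3 surfaces by Kondō [Kon98]. The form $q$ imitates the Beauville–Bogomolov form, and the configuration of Section 5.4 is modelled on Vinberg's K3 surface of discriminant $3$ [Vin83]. No hyperkähler geometry is used.

### Plan of the paper

In Section 2 we introduce the form $q$ and a criterion for being a pseudo-automorphism. In Section 3 we construct $\Phi$ and prove Theorem 1.1. In Section 4 we construct $\Psi$. In Section 5 we prove Theorems 1.3 and 1.4.

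## 2 The space $\overline M_{0,7}$ & some tools

In Section 2.1 we recall standard facts, for which we refer to [Kee92, Kap93]. Sections 2.2 and 2.3 introduce the two invariants used throughout.

### 2.1 Definitions

The ground field $k$ is algebraically closed. We represent the marked points by vectors $x_i\in k^2$ and write $\langle ij\rangle=\det(x_i,x_j)$. The boundary of $X$ has simple normal crossings. Its components are the $21$ divisors $D_{ij}$ and $35$ divisors $\delta_I$ indexed by triples. For $|J|=4$ we set $\delta_J=\delta_{J^c}$, and we write $D=\sum D_{ij}$. The group $\mathrm{Pic}(X)$ has rank $42$. It is generated by the boundary, with relations generated by the divisors of cross-ratios.

The morphism to the symmetric GIT quotient of $(\mathbb P^1)^7$ contracts exactly the $\delta_I$. Generically it blows up the locus where the points of $I$ coincide. The factors give rational classes $h_i$ with
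$$h_i+h_j=D_{ij}+\sum_{I\supset\{i,j\}}\delta_I.$$
If an $\mathrm{SL}_2$-invariant polynomial has degree $d_i$ in $x_i$ and order $m_I$ along $\delta_I$, the strict transform of its divisor has class $\sum d_ih_i-\sum m_I\delta_I$.

Sending $x_7$ to infinity gives Kapranov's morphism $X\to\mathbb P(B)$, where $B=k^6/k(1,\dots,1)$. For $J\subset\{1,\dots,6\}$, the boundary divisor indexed by $J$ is obtained by blowing up the locus where the $x_j$, $j\in J$, coincide.

Linear forms on $N$ are the functions $\phi$ on triples for which there are numbers $c_i$ with
$$\sum_{I\supset\{i,j\}}\phi(I)=c_i+c_j\quad\text{for all } i\ne j.$$
We call such functions *balanced*. The value of the form on $h_i$ is $c_i$.

### 2.2 A quadratic form

**Lemma 2.1.**

1. *The $D_{ij}$ are linearly independent, and $D$ is the only effective divisor in its class.*
2. *There is a symmetric bilinear form $q$ on $N$, of signature $(1,20)$, such that $q(\delta_I,\delta_J)$ is $-2$ if $I=J$, is $1$ if $I\cap J=\emptyset$, and is $0$ otherwise.*
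3. *Every prime divisor $P\ne\delta_I$ satisfies $q(P,\delta_I)\ge0$.*

*Proof.* For a pair or a triple $J$, fix a general component carrying $J$ and general positions for the other points, and move the node along the second component. The resulting curves $\ell_J$ cover the boundary divisor indexed by $J$. Their intersection numbers are standard [KM13, Lemma 4.8].

For a pair, $\ell_J\cdot D_J=-3$ and $\ell_J$ misses the other $D_{ij}$. This gives independence. It also shows that an effective divisor in the class of $D$ contains every $D_{ij}$, which proves 1.

For a triple, $\ell_I$ misses $D$, and $\ell_I\cdot\delta_J$ is the number given in 2. So $q$ is well defined and $q(\delta_I,\cdot)$ is intersection with $\ell_I$, which proves 3. The Gram matrix is the adjacency matrix of the Kneser graph $K(7,3)$ minus twice the identity. This graph has eigenvalues $4,2,-1,-3$ with multiplicities $1,14,14,6$ [GR01]. As $\dim N=21$, the signature follows. ∎

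Set
$$w=\tfrac12\sum_I\delta_I,\qquad \deg\alpha=q(w,\alpha).$$
Then $\deg\delta_I=1$. By Lemma 2.1, a prime divisor has non-negative degree, and has degree zero only if its class in $N$ vanishes. Moreover, $q(h_i,\delta_I)$ is $-1$ if $i\in I$ and $1$ otherwise. Hence
$$q\Big(\sum_i d_ih_i-\sum_J m_J\delta_J,\ \delta_I\Big)=\sum_{i\notin I}d_i-\sum_{i\in I}d_i+2m_I-\sum_{J\cap I=\emptyset}m_J.\tag{2.1}$$

### 2.3 The tricanonical form

Let $\mathrm{vol}$ be a volume form on $B$ and let $\Delta(x)=\prod_{i<j\le6}(x_i-x_j)$. Consider the rational tricanonical form
$$\omega=\mathrm{vol}(x,dx)^{\otimes3}/\Delta(x)$$
on $\mathbb P(B)$. Along the divisor where $m$ of the six points collide, its order is $3(m-2)-\binom m2$. For $m=2,3,4,5$ this is $-1,0,0,-1$. So $\mathrm{div}\,\omega=-D$, and $S_7$ preserves $\omega$ up to constants.

**Lemma 2.2.** *A birational self-map of $X$ that preserves $\omega$ up to a constant is a pseudo-automorphism, and it permutes the $D_{ij}$.*

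*Proof.* Let $E$ be a prime divisor on a normal birational model, whose center on $X$ has codimension $c\ge2$. Choose local coordinates in which the center is $t_1=\dots=t_c=0$ and the components of $D$ containing it are coordinate hyperplanes. Set $a=\sum_{i\le c}\mathrm{ord}_E\,t_i\ge2$. The form $\bigwedge dt_i/t_i$ has at most a simple pole along $E$, so
$$\mathrm{ord}_E\,\omega\ge3(a-1)-a\ge1.$$
Thus the prime divisors of $X$ are exactly the divisorial valuations along which $\omega$ has order at most $0$. The $D_{ij}$ are those with order $-1$. ∎

## 3 Explicit involution I - the Fano plane

In this section the characteristic is arbitrary. We define $\Phi$ and state its main property in Section 3.1. We show in Section 3.2 that it preserves $\omega$, and we conclude in Sections 3.3 and 3.4.

### 3.1 Definition and main theorem

Consider the Fano plane on $\mathbb Z/7$ with lines $L_j=\{i:i+j\in\{1,2,4\}\}$. Note that $i\in L_j$ if and only if $j\in L_i$. A triple that is not a line is a *triangle*, and it has three *sides*.

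The lines through a point $p$ split the other points into pairs $\{a,a'\}$, $\{b,b'\}$, $\{c,c'\}$. A triple is *$p$-transversal* if it contains one point of each pair. Let $Q_a,Q_b,Q_c$ be the binary quadratics with these pairs as roots, and set
$$S_p(x)=\det(Q_a,Q_b,Q_c).$$
The equation $S_p=0$ says that the three pairs are in involution, which is the dSKP equation [AdTM22, Remark 2.3]. Let $U\subset M_{0,7}$ be the open set where no $S_p$ vanishes.

Let $M(x)$ be the $7\times7$ matrix whose row $j$, for $L_j=\{a,b,c\}$, records the relation
$$\langle bc\rangle x_a+\langle ca\rangle x_b+\langle ab\rangle x_c=0.$$
Its right kernel contains the two coordinates of $x$. When the rank is $5$, a basis of the left kernel gives seven vectors $y_j\in k^2$. Rescaling the $x_i$ only rescales the $y_j$, so we may set $\Phi(x)=y$.

**Lemma 3.1.** *The map $\Phi$ is an involution of $U$. If $L_l$ and $L_m$ meet at $p$, and $\{p,i,j\}$ is the third line through $p$, then up to a common factor*
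$$\langle y_ly_m\rangle=\pm\langle ij\rangle\,S_p(x).\tag{3.1}$$

*Proof.* Delete rows $l,m$ and columns $a,a'$. Column $p$ now has the single entry $\pm\langle ij\rangle$. The remaining $4\times4$ determinant has two terms, and equals
$$\pm\big(Q_b(x_a)Q_c(x_{a'})-Q_c(x_a)Q_b(x_{a'})\big)=\pm\langle aa'\rangle S_p.$$
So the rank is $5$ on $U$. For a matrix of rank $5$, this minor is $\pm\langle y_ly_m\rangle\langle aa'\rangle$ times a non-zero factor that does not depend on the deleted rows and columns. This proves (3.1). In particular the points $y_j$ are distinct.

Column $p$ of $M(x)$ is a non-trivial relation among the $y_j$ with $j\in L_p$. It is therefore proportional to row $p$ of $M(y)$. Hence $M(y)$ has rank $5$ and its left kernel is $x$, up to rescaling. Applying (3.1) to $y$ shows that $y\in U$. ∎

Let $f\in N$ be the class such that $q(f,\delta_I)$ is $1$ on lines and $0$ on triangles.

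**Theorem 3.2.** *The map $\Phi$ is a pseudo-automorphism of $X$. It permutes the $D_{ij}$, acts on $N$ by an isometry, and satisfies $\Phi w=w+6f$.*

### 3.2 Invariance of the tricanonical form

On $M_{0,7}$, the equation $S_p=0$ is linear in $x_{c'}$ and determines this point from the others. So it defines a prime divisor $V_p$ with multiplicity one.

If the points of a $p$-transversal triple coincide, the three quadratics have a common root and $S_p$ vanishes. The order is one, since moving one of the three points takes one quadratic out of the plane spanned by the other two. If the points of any other triple coincide, the quadratics remain generically independent. Therefore
$$V_p=\sum_{i\ne p}h_i-\sum_{I\ p\text{-transversal}}\delta_I.\tag{3.2}$$

**Proposition 3.3.** *The map $\Phi$ preserves $\omega$ up to a constant.*

*Proof.* A unit on $U$ is a constant times a monomial in the $\langle ij\rangle$ and the $S_p$, of degree zero in each point. The collineation group is transitive on points and on pairs. So every unit with invariant divisor is a constant times a power of
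$$J=\prod_{i<j}\langle ij\rangle\Big/\prod_pS_p.$$
Since $\Phi$ normalizes the collineation group, up to constants we have $\Phi^*\omega=J^a\omega$ for some integer $a$, and $\Phi^*J=J^{\pm1}$.

To find the sign, choose vectors $y_l$ that are regular at the generic point of $V_p$ and satisfy (3.1). There, exactly the three points $y_l$ with $l\in L_p$ coincide, and the numerator of $J(y)$ has order $3$. The line $L_p$ is $p'$-transversal for the four points $p'\notin L_p$, so the denominator has order at least $4$. Thus $\Phi^*J$ has a pole along $V_p$, as $J$ does, and the sign is $+$. Now $\Phi^2=\mathrm{id}$ gives $2a=0$. ∎

### 3.3 Proof of Theorem 3.2

By Lemma 2.2, $\Phi$ is a pseudo-automorphism that permutes the $D_{ij}$. By (3.1), it exchanges $V_p$ and $\delta_{L_p}$.

Let $t$ be a triangle, and let $t^*$ be the set of indices of its sides. The triangle is $p$-transversal for a single point $p$, namely the point on none of its sides. By (3.1), the order of $\langle y_ly_m\rangle$ along $\delta_t$ is $1$ if $l,m\notin t^*$ and is $0$ otherwise. Hence $\Phi(\delta_t)=\delta_{t^*}$.

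We now compare Gram matrices. Two triangles are disjoint if and only if they have no common side, so $q(\delta_t,\delta_{t'})$ is preserved. By (2.1) and (3.2),
$$q(V_p,\delta_I)=\begin{cases}1&\text{if $I$ is $p$-transversal},\\2&\text{if $I$ is a line through $p$},\\0&\text{otherwise.}\end{cases}\tag{3.3}$$
In particular $q(V_p,\delta_t)=q(\delta_{L_p},\delta_{t^*})$.

This balanced function has all $c_i=1$. So $q(V_p,V_{p'})$ is $6$ minus the sum of (3.3) over the $p'$-transversal triples. That sum is $8$ if $p=p'$ and $6$ otherwise. Therefore $q(V_p,V_{p'})=q(\delta_{L_p},\delta_{L_{p'}})$, and $\Phi$ is an isometry.

Finally, $2\Phi w=\sum_t\delta_t+\sum_pV_p$. This class pairs to $1+1$ with a triangle and to $4+10$ with a line. Hence $\Phi w=w+6f$. ∎

### 3.4 Proof of Theorem 1.1

There are $30$ Fano planes on seven labelled points. Each gives a class $f$ and a conjugate $\Phi_f$ of $\Phi$, with
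$$\deg\Phi_f\alpha=\deg\alpha+6\,q(f,\alpha).\tag{3.4}$$
A triple is a line in six of these planes, so the mean of the classes $f$ is $w/5$. The mean of (3.4) is thus $\frac{11}5\deg\alpha$. Starting from $\delta_{123}$ and choosing the best plane at each step, we obtain prime divisors of unbounded degree.

Let $\mathcal K$ be the closed cone spanned by the prime divisors other than $\delta_I$. The curve $\ell_I$ is negative on $\delta_I$ and non-negative on $\mathcal K$. The cone $\overline{\mathrm{Eff}}(X)=\mathbb R_{\ge0}\delta_I+\mathcal K$ contains no line. It follows that $\delta_I$ spans an extremal ray, and that this ray contains no other prime divisor. Pseudo-automorphisms preserve both properties, so we get infinitely many extremal rays.

For $n\ge7$, let $\pi:\overline M_{0,n}\to X$ be a forgetful map and let $A$ be ample. The class $\pi_*(\pi^*\alpha\cdot A^{n-7})$ is a positive multiple of $\alpha$. So $\alpha$ is pseudo-effective if and only if $\pi^*\alpha$ is. Hence $\overline{\mathrm{Eff}}(X)$ is a linear section of $\overline{\mathrm{Eff}}(\overline M_{0,n})$, and the latter is not polyhedral. A finitely generated Cox ring would make it polyhedral. ∎

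## 4 Explicit involution II - the icosahedron

In this section the characteristic is not $2$, and $x_7=\infty$. We follow the same three steps as in Section 3.

### 4.1 Definition and main theorem

Label the vertices of an icosahedron by $1,\dots,6$, giving antipodal vertices the same label. The twenty faces give ten triples, which we also call *faces*. Each pair lies in two faces, the complement of a face is not a face, and the faces are adjacent as in the Petersen graph. Given a label $a$, the other five can be numbered modulo $5$ so that the faces are
$$F_i=\{a,i,i+1\},\qquad F_i'=\{i,i+1,i+3\}.\tag{4.1}$$

Let $T,T'$ be adjacent faces of the icosahedron, whose common edge runs from $i$ to $j$ counterclockwise around $T$. Set $K_{TT'}=x_j-x_i$. This is the rule of [AdTM22], applied to the dodecahedral graph.

The matrix $K$ is skew-symmetric, and it changes sign under the antipodal map. So it exchanges the spaces $W_+$ and $W_-$ of even and odd functions on faces. Choose one face in each antipodal pair. The restrictions of $K$ to $W_\pm$ are then $10\times10$ matrices $K_\pm$, with $K_-=-K_+^t$ and $K_+\mathbf1=0$.

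For $i\in T$, let $T_i$ be the neighbor of $T$ opposite to $i$. If the three numbers $x_i$, $i\in T$, are not all equal, row $T$ of $K\phi=0$ says that $\phi(T_i)=\lambda(x_i)$ for some affine function $\lambda$.

**Lemma 4.1.** *For general $x$, the matrix $K_+$ has rank $9$.*

*Proof.* Divide the rows $F_i$ by $x_a$ and let $x_a\to\infty$. These rows become $\phi(F_{i-1})=\phi(F_{i+1})$. After subtracting a constant, $\phi$ vanishes on all the $F_i$. The other rows then read
$$(x_i-x_{i+3})\,\phi(F'_{i+2})=(x_{i+1}-x_{i+3})\,\phi(F'_{i+3}).$$
The product of the five ratios of coefficients is $-1\ne1$. Hence $\phi=0$. ∎

The cofactor $z_T$ of $K_+$ in row $T$ does not depend on the column. It is a form of degree $9$ on $B$, and it is non-zero for every $T$ by symmetry. We view $z$ as an odd function, so that $Kz=0$. For an edge $ij$ with adjacent faces $T,T'$, set
$$y_j-y_i=z_Tz_{T'}\,(x_j-x_i).\tag{4.2}$$
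The right-hand side sums to zero around each face, because $Kz=0$. So it is the differential of a function $y$ on the twelve vertices. This differential is invariant under the antipodal map. Hence $y(-p)-y(p)$ is a constant equal to its opposite, and it vanishes. Thus $y\in B$, and we set $\Psi(x)=y$.

Let $\Pi$ be the product of the ten $z_T$. From $K_+(y)=\mathrm{diag}(z)K_-(x)\,\mathrm{diag}(z)$ we get
$$z_T(y)=-\Pi^2/z_T(x).\tag{4.3}$$
Therefore $\Psi$ is a birational involution.

Let $\Sigma_1,\Sigma_2,\Sigma_3$ be the sums of the $\delta_I$ over the faces, over the other triples of $\{1,\dots,6\}$, and over the triples containing $7$. Let $\psi$ be the hyperplane class of $\mathbb P(B)$. In $N$, it is the sum of the $\delta_J$ with $\{1,2\}\subset J\subset\{1,\dots,6\}$ and $|J|\in\{3,4\}$. It follows that $q(\psi,\delta_I)$ is $1$ if $7\notin I$ and $0$ otherwise. Set
$$v=9\psi-2\Sigma_1-\Sigma_2-3\Sigma_3.$$
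Then $q(v,\delta_I)$ is $3$ on faces and $0$ on the other $25$ triples. Consequently $q(v)=-6$ and $\deg v=15$.

**Theorem 4.2.** *The map $\Psi$ is a pseudo-automorphism of $X$. It permutes the $D_{ij}$ and acts on $N$ as the reflection $\alpha\mapsto\alpha+\frac13q(v,\alpha)v$.*

### 4.2 Invariance of the tricanonical form

**Proposition 4.3.** *We have $\Psi^*\omega=\pm\omega$.*

*Proof.* Let $C$ be the $15$-dimensional space of antisymmetric functions on pairs of labels. Summing around faces defines a map $d:C\to W_-$. Its kernel is $B$ by the argument above, so $d$ is onto.

For $\phi\in W_+$, let $A_x\phi\in C$ take the value $(\phi_T+\phi_{T'})(x_j-x_i)$ on the edge $ij$. Then $dA_x=K_+(x)$ and $A_x\mathbf1=2x$. Let $\Theta$ be the diagonal operator on $C$ with entries $z_Tz_{T'}$. We have
$$y=\Theta x,\qquad A_y=\Theta A_x,\qquad \dot y=\Theta\big(\dot x+A_x(\dot z/z)\big),\qquad\det\Theta=\pm\Pi^3.$$

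Take four tangent vectors, written collectively as $\dot x$. Let $\varepsilon$ stand for nine of the ten basis vectors of $W_+$, and let $u\in C$. The image of $A_x$ is spanned by $x$ and $A_x\varepsilon$. Therefore
$$\det(y,\dot y,\Theta u,A_y\varepsilon)=\det\Theta\cdot\det(x,\dot x,u,A_x\varepsilon).$$
We factor both sides through the sequence $B\to C\to W_-$ and expand in cofactors. This gives
$$\mathrm{vol}(y,\dot y)\sum_Tz_T(y)(d\Theta u)_T=\pm\Pi^3\,\mathrm{vol}(x,\dot x)\sum_Tz_T\,(du)_T.$$
As $z$ is odd, there is an edge whose faces satisfy $z_T\ne z_{T'}$. Let $u$ be its indicator. The sum on the right is $z_T-z_{T'}$, and by (4.3) the sum on the left is $\Pi^2(z_T-z_{T'})$. Hence $\mathrm{vol}(y,\dot y)=\pm\Pi\,\mathrm{vol}(x,\dot x)$. By (4.2), $\Delta(y)=\pm\Pi^3\Delta(x)$, and the claim follows. ∎

### 4.3 Proof of Theorem 4.2

By Lemma 2.2, $\Psi$ is a pseudo-automorphism that permutes the $D_{ij}$. In this proof we ignore the components of $D$ in all divisors.

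**The $25$ triples that are not faces.** For a label $a$, set
$$u_a=\prod_{\{a,i,j\}\text{ a face}}(x_i-x_j)^3\Big/\Delta(x).$$
By (4.1), every face contains exactly one of the five pairs in the numerator. Hence $\Psi^*u_a=\pm u_a$. The order of $u_a$ along $\delta_I$ is as follows.

- If $I$ is a face, it is $0$.
- If $I$ is another triple of $\{1,\dots,6\}$, it is $-3$ when $a\in I$ and $3$ otherwise.
- If $I=\{i,j,7\}$, it is $3$ when $a\in I$, is $0$ when $\{a,i,j\}$ is a face, and is $-3$ otherwise.

The six orders thus distinguish each of these $25$ divisors from every other prime divisor outside $D$. So $\Psi$ fixes each of them.

**The divisor of $z_T$.** Regard $\mathrm{div}\,z_T$ as a member of $|9\psi|$. We claim that
$$Z_T=\mathrm{div}\,z_T-2\Sigma_1-\Sigma_2-3\Sigma_3+\delta_T$$
is effective. Its class is $\delta_T+v$.

When the points of a face $T'$ coincide, row $T'$ and column $T'$ of $K_+$ vanish, and their common entry is identically zero. Computing $z_T$ by deleting another column shows that its order along $\delta_{T'}$ is at least $2$ if $T'\ne T$, and at least $1$ if $T'=T$.

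Now suppose that the three points outside a face $T'$ coincide, at $0$ say. For an affine function $\lambda$, set $\phi(T')=\lambda(0)$ and $\phi(T'_j)=\lambda(x_j)$. Each of the six other faces is opposite to a vertex $l\in T'$ of a unique $T'_j$, and we give it the value $\lambda(x_l)$. Rows $T'$ and $T'_j$ of $K\phi=0$ hold by construction.

For $T'=\{i,j,l\}$, the five faces around $i$ carry in cyclic order the values
$$\lambda(0),\ \lambda(x_j),\ \lambda(x_l),\ \lambda(x_j),\ \lambda(x_l).$$
So the six other rows hold too. Thus $K_+$ has corank at least $2$, and $z_T$ vanishes along $\Sigma_2$.

Finally, the effective divisor $\mathrm{div}\,z_T-2\Sigma_1-\Sigma_2+\delta_T$ pairs to at most $-5$ with each $\delta_{ij7}$. By Lemma 2.1, it contains $\delta_{ij7}$ at least three times. This proves the claim.

**The faces.** For a face $T=\{i,j,l\}$, let $u=(x_i-x_j)/(x_i-x_l)$. Then $\Psi^*u/u=\pm z_{T_l}/z_{T_j}$. Taking divisors gives
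$$Z_{T_l}-\Psi\delta_{T_l}=Z_{T_j}-\Psi\delta_{T_j}.$$
The Petersen graph is connected and not bipartite, so $G=Z_T-\Psi\delta_T$ does not depend on $T$. It is effective, because the $\Psi\delta_T$ are distinct prime divisors. On $N$ we obtain
$$\Psi\alpha=\alpha+\tfrac13q(v,\alpha)(v-G).$$
Since $\Psi^2=\mathrm{id}$, either $G=v$ in $N$ or $q(v,G)=0$.

In the first case, Lemma 2.1 gives $\Psi\delta_T=\delta_T$ for every $T$. The ratios of the $z_T$ then have divisors supported on $D$, so they are constant. But a fixed vector killed by $K(x)$ for all $x$ takes equal values on the three neighbors of each face. It is therefore constant on the icosahedron, whereas $z$ is odd. So $q(v,G)=0$.

If $I$ is not a face, choose a face $T$ that meets it. Then $0\le q(\Psi\delta_T,\delta_I)=-q(G,\delta_I)$. Pairing with the $\delta_I$ shows that
$$w=\tfrac52\Sigma_2+2\Sigma_3-\tfrac52v.$$
Hence $\deg G\le0$. As $G$ is effective, its class in $N$ is zero. ∎

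## 5 Effective cone and pseudo-automorphism group

From now on the characteristic is not $2$ or $3$. Section 5.1 studies the divisor $H$. Section 5.2 proves a lattice-theoretic inequality, from which we deduce the two remaining theorems. We write
$$\mathcal Q=\{\alpha\in N:\ q(\alpha)\ge0,\ \deg\alpha\ge0\}.$$
This cone is self-dual and $\Gamma$-invariant.

### 5.1 The divisor $H$

Split the seven labels into two triples $A,A'$ and a point $c$. Set
$$e=\sum_{i\ne c}h_i+2h_c-\sum_{a\in A,\,b\in A'}\delta_{abc}.$$
By (2.1), $q(e,\delta_I)$ is $2$ on the eleven triples $A$, $A'$, $\{a,b,c\}$, and $0$ on the others. It follows that $q(e)=-2$.

**Lemma 5.1.** *The divisor $H$ attached to this splitting is prime, and its class is a positive multiple of $e$. Every other prime divisor $P$ satisfies $q(P,e)\ge0$.*

*Proof.* Let $P_A,P_{A'}$ be the cubics with roots $A,A'$. Write
$$P_A(s)P_{A'}(x_c)-P_{A'}(s)P_A(x_c)=\langle s\,x_c\rangle R(s).$$
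The divisor $H$ is defined by the discriminant of $R$. This has degree $4$ in $x_c$ and degree $2$ in the other points.

Along $\delta_{abc}$, the quadratic $R$ vanishes to first order. Its leading term is a general member of the pencil spanned by $P_A/(s-x_a)$ and $P_{A'}/(s-x_b)$, so the discriminant has order $2$. Along any other $\delta_I$, the roots of $R$ remain generically distinct. Indeed, either $c\notin I$ and we have a general member of a pencil containing a reduced cubic, or $R$ is given by two distinct points of $A$ or of $A'$. So the discriminant gives the class $2e$.

On $H$, send the double root of $R$ to infinity and take the cubics monic. After a translation, both triples have sum zero, and $x_c$ is the root of $P_A-P_{A'}$, which has degree at most one. This parametrization shows that $H$ is irreducible. Multiplying the points of $A'$ by a parameter $\kappa$ gives curves that cover $H$.

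A general such curve meets the boundary only in $\delta_{A'}$ at $\kappa=0$, in $\delta_A$ at $\kappa=\infty$, and at the values of $\kappa$ where some $x_a$ equals some $x_b$. At such a value, $x_c$ collides with them. The limit of $(x_c-x_b)/(x_c-x_a)$ is $P_A'(x_a)/P_{A'}'(x_a)$, which differs from $0,1,\infty$. So the curve meets only $\delta_{abc}$ there.

The curve therefore defines a non-zero, non-negative balanced function $\phi$ supported on the eleven triples. The pair sums give $c_a=\phi(A)/2$, $c_b=\phi(A')/2$ and $\phi(\{a,b,c\})=c_a+c_b$. The pairs containing $c$ then give $c_a=c_b$. Hence $\phi$ is a positive multiple of $q(e,\cdot)$, which proves the last claim. ∎

### 5.2 Leech roots

Let $\mathcal D\subset N$ be the cone of classes that pair non-negatively with the $\delta_I$ and with all $S_7$-translates of $e$, $f$ and $v$. It contains $w$ in its interior. Our goal is to show that $\mathcal D\subset\mathcal Q$.

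**Lemma 5.2.** *Let $\phi$ be a balanced function with values in $\mathbb Z_{\ge0}$, whose values sum to $s\in\{2,7,10,11\}$. Then $s\ne2$, and up to $S_7$ the function $\phi$ is the pairing with $f$, $v/3$ or $e/2$.*

*Proof.* We have $\sum c_i=s/2$, $c_i+c_j\in\mathbb Z_{\ge0}$ and
$$2\sum_{I\ni i}\phi(I)=5c_i+s/2.$$
Hence $2c_i$ is an integer congruent to $-s$ modulo $4$. If some $c_i$ is negative, then $s/2\ge5|c_i|$. This excludes $s=2$. Up to order, it leaves
$$c=(\tfrac12,\dots,\tfrac12),\qquad(1,\dots,1,-1),\qquad(\tfrac12,\dots,\tfrac12,\tfrac52).$$
In the first case every pair is covered once, and we have a Fano plane. In the second we have a twofold triple system on six points, which is classically unique and given by (4.1). In the third, the triples through the last point define a cubic graph on the six others. Its complement is a union of edge-disjoint triangles, hence of two disjoint triangles. This is $e/2$. ∎

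Let $\Lambda$ be the Leech lattice, with minimal norm $4$. Equip $\mathrm{II}=\Lambda\oplus\mathbb Z^2$ with the even unimodular form $q(\lambda,m,n)=2mn-|\lambda|^2$. Set
$$\rho=(0,0,1),\qquad r_\lambda=(\lambda,1,|\lambda|^2/2-1).$$
Then $q(r_\lambda,\rho)=1$ and $q(r_\lambda,r_\mu)=|\lambda-\mu|^2/2-2$. We use two classical theorems.

- (Conway–Parker–Sloane [CS99, Chapter 23].) The covering radius of $\Lambda$ is $\sqrt2$. It is attained only at vertices of Voronoi cells, hence at countably many points.
- (Conway [CS99, Chapter 27].) The $r_\lambda$ are the simple roots of the group $\mathcal W$ generated by the reflections in the vectors of norm $-2$ of $\mathrm{II}$. We denote by $\mathcal C$ the corresponding closed chamber in the positive cone.

Use the standard coordinates for $\sqrt8\,\Lambda$. Fix an octad $O=\{0,1,\dots,7\}$ and a point $\infty\notin O$. For a triple $I$, let $O_I$ be the octad containing $I\cup\{0,\infty\}$. It meets $O$ in $I\cup\{0\}$.

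If $I\ne J$ meet, then $|O_I\cap O_J|=4$. If they are disjoint, then $|O_I\cap O_J|=2$, since otherwise $O_I+O_J$ would be an octad meeting $O$ in six points. So the roots $r_I$ attached to the vectors $2\cdot\mathbf1_{O_I}$ have the same Gram matrix as the $\delta_I$.

Consider also the five vectors
$$\mathbf1+4\cdot\mathbf1_{\{0\}},\qquad0,\qquad\mathbf1+4\cdot\mathbf1_{\{\infty\}},\qquad2\cdot\mathbf1_O,\qquad4\cdot\mathbf1_{\{0,\infty\}}.$$
Consecutive ones are at squared distance $48$. The other pairs are at squared distance $32$, as is each of the five from each $2\cdot\mathbf1_{O_I}$. Their roots $r_1,\dots,r_5$ thus span a lattice $R$ of type $A_5$ orthogonal to the $r_I$. By dimension, $\delta_I\mapsto r_I$ identifies $N$ with $R^\perp\otimes\mathbb R$. The projection of $\rho$ to $N$ is $w$.

**Proposition 5.3.** *We have $\mathcal D\subset\mathcal Q$ and $\mathcal D\subset\mathcal C$.*

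*Proof.* Let $r$ be a simple root other than the $r_j$ and the $r_I$. Let $\bar r$ be its projection to $N$, and set $n_j=q(r,r_j)\ge0$. With $\varpi_j$ the fundamental weights of $A_5$,
$$2\deg\bar r=2+\sum_jj(6-j)\,n_j,\qquad q(\bar r)=-2+\Big|\sum_jn_j\varpi_j\Big|^2.$$
If $\sum n_j\ge2$, then $q(\bar r)\ge0$, so $\bar r\in\mathcal Q$. Otherwise $I\mapsto q(r,r_I)$ satisfies the hypotheses of Lemma 5.2, so $\bar r$ is a translate of $f$, $v/3$ or $e/2$. In both cases $r$ is non-negative on $\mathcal D\cap\mathcal Q$. The same holds for the $r_j$ and the $r_I$, so $\mathcal D\cap\mathcal Q\subset\mathcal C$.

Suppose that $\mathcal D\not\subset\mathcal Q$. As $w$ is interior to both cones, $\mathcal D$ then contains uncountably many isotropic rays of $\mathcal Q$. Each is spanned by a vector $(y,1,|y|^2/2)$, which pairs to $|y-\lambda|^2/2-1$ with $r_\lambda$. So uncountably many points $y$ are at distance at least $\sqrt2$ from $\Lambda$, a contradiction. ∎

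### 5.3 Proof of Theorem 1.3

Let $\mathcal P\subset N$ be the cone of classes that pair non-negatively with $\mathcal R$. By Lemmas 2.1 and 5.1 and the $\Gamma$-invariance of $q$, distinct prime divisors pair non-negatively whenever one of them is in $\mathcal R$. So $\mathcal P$ contains every prime divisor outside $\mathcal R$. It also contains the ample classes, so it has non-empty interior.

Let $\alpha\in\mathcal P$ be rational. The degrees of its $\Gamma$-translates are non-negative and have bounded denominators. Choose a translate $\beta$ of minimal degree. By (3.4) and the identity
$$\deg\Psi\beta=\deg\beta+5\,q(v,\beta),$$
it pairs non-negatively with all translates of $f$ and $v$. We have shown that
$$\text{every rational class in $\mathcal P$ has a $\Gamma$-translate in $\mathcal D$.}\tag{5.1}$$

By Proposition 5.3 and density, $\mathcal P\subset\mathcal Q$. Thus prime divisors outside $\mathcal R$ satisfy $q\ge0$, while those in $\mathcal R$ satisfy $q<0$.

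The closed cone $\mathcal E$ spanned by $\mathcal R$ is dual to $\mathcal P$. Since $\mathcal Q$ is self-dual,
$$\mathcal P\subset\mathcal Q\subset\mathcal E.\tag{5.2}$$
Hence $\mathcal E$ contains every prime divisor. ∎

### 5.4 Proof of Theorem 1.4

Let $g$ be a pseudo-automorphism. It preserves the class $-3K_X$, hence the divisor $D$ by Lemma 2.1. So it acts on $N$, preserving $\mathcal E$ and the lattice $N_{\mathbb Z}$ spanned by the $\delta_I$.

**The map $g$ preserves $q$.** Fix a splitting $A,A',c$. For $a\in A$, set
$$Y_a=3\,\delta_{(A\setminus a)\cup c}+2\sum_{\{b,b'\}\subset A'}\delta_{abb'}+\sum_{b\in A'}\delta_{(A\setminus a)\cup b}.$$
These are three mutually orthogonal configurations of type $\tilde E_6$. Each pairs to $3$ with $\delta_{A'}$, to $2$ with the $\delta_{abc}$, to $1$ with the $\delta_{bb'c}$, and to $0$ with the other $\delta_I$. So all three have the isotropic class
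$$\xi=e+\delta_A.$$
Their components, together with $e$, span the hyperplane $\xi^\perp$.

The divisors $Y_a$ have no common component, and neither do their images. Hence $\xi$ and $g\xi$ lie in $\mathcal P$. The form $q(\xi,\cdot)$ supports $\mathcal E$ at $\xi$, so $\xi$ and $g\xi$ lie on the boundary of $\mathcal E$. By (5.2), $q(g\xi)=0$.

The form $q(g\xi,\cdot)$ is non-negative on $\mathcal E$ and vanishes at $g\xi$. It therefore vanishes on $ge$ and on the images of all components of the $Y_a$. So there is a number $\kappa_\xi$ with
$$q(g\xi,g\alpha)=\kappa_\xi\,q(\xi,\alpha)\quad\text{for all }\alpha.$$
Non-proportional isotropic vectors are never orthogonal, so by symmetry $\kappa_\xi$ is the same for all splittings.

Exchanging $A$ and $A'$ changes $\xi$ by $\delta_{A'}-\delta_A$. Since the Kneser graph is connected and $\deg\xi>0$, the classes $\xi$ span $N$. Thus $g$ multiplies $q$ by a constant. This constant is $1$, because $\det g=\pm1$ and $\dim N$ is odd.

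**The lattice.** The lattice $R$ has squarefree discriminant $6$. So it is primitive, and $R^\perp$ has discriminant group $\mathbb Z/6$.

Take $\xi$, $e$, one class $\delta_{bb'c}$, and the $18$ components of the $Y_a$ orthogonal to that class. They span the orthogonal sum of a hyperbolic plane, $A_1$ and $E_6^3$. This sublattice of $N_{\mathbb Z}$ has discriminant $54$, hence index $3$ in $R^\perp$. A second class $\delta_{bb''c}$ pairs with each $E_6$ as a minuscule weight, so it is not in the sublattice. Hence $N_{\mathbb Z}=R^\perp$.

Now $g$ acts on $\mathbb Z/6$ by $\pm1$. Letting it act on $R$ by the same sign extends it to an isometry of $\mathrm{II}$ that preserves the positive cone.

**Reduction.** By Theorem 1.3, $g$ preserves $\mathcal R$ and therefore $\mathcal P$. By (5.1), after composing $g$ with an element of $\Gamma$, we may assume that $gw\in\mathcal D\subset\mathcal C$.

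Write $g=\sigma h$ with $\sigma\in\mathcal W$ and $h\mathcal C=\mathcal C$. Then $h$ permutes the simple roots, so it fixes $\rho$. Both $hw$ and $\sigma hw$ lie in the chamber $\mathcal C$, so they are equal. Hence
$$q(gw,w)=q(hw,\rho)=q(w,\rho)=q(w).$$
Since also $q(gw)=q(w)$, we get $gw=w$.

Each $g\delta_I$ is thus a prime divisor of degree $1$. By Lemma 2.1 and the case $s=2$ of Lemma 5.2, it is one of the $\delta_J$. So $g$ induces an automorphism of the Kneser graph $K(7,3)$, whose automorphism group is $S_7$ [GR01]. We may therefore assume that $g$ fixes every $\delta_I$.

For a cross-ratio $u$, the function $g^*u/u$ then has divisor supported on $D$. It is constant by Lemma 2.1. The same holds for the cross-ratio $1-u$, which forces $g^*u=u$. Cross-ratios generate the function field of $X$, so $g$ is the identity. ∎
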